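\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\F{\mathbb{F}}
\newcommand\m{\mathsf{m}}
\newcommand\cS{\mathcal{S}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\title{Local limit theorems with arbitrary critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponents $\alpha$ that occur in a local limit theorem $p_n(e,e)\sim CR^{-n}n^{-\alpha}$ for a finitely supported symmetric random walk on a non-amenable group. They are all the real numbers $\alpha\geq 3/2$, and each of them occurs on a relatively hyperbolic group. We also determine which powers of $\log n$ can accompany them. We then show that the exponent can vary continuously with the measure. On a finitely presented group $\Z^3\rtimes(\Z^5*\F_3)$, every real $\alpha>4$ is obtained by changing the weights of the standard generators.
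\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a finitely generated group $\Gamma$ and let $p_n(x,y)=\mu^{*n}(x^{-1}y)$ be the transition probabilities of the associated random walk. We call the walk \emph{standard} if $\mu$ is symmetric, its support is a finite generating set, and $p_n(e,e)>0$ for all large $n$. Many standard walks satisfy a local limit theorem
\begin{equation}\label{LLT}
p_n(e,e)\sim CR^{-n}n^{-\alpha},
\end{equation}
with $C>0$ and $R\geq 1$. The number $\alpha$ is the \emph{critical exponent} of the walk. This paper is about two questions. Which numbers are critical exponents? To what extent is the exponent determined by the group?

For amenable groups, both answers are classical. By theorems of Kesten, Varopoulos and Gromov, (\ref{LLT}) forces $\Gamma$ to have polynomial growth of integer degree $2\alpha$, see \cite{Woess}. P.~Gerl \cite{Gerl} conjectured that $\alpha$ always depends on $\Gamma$ alone. This is true for non-elementary hyperbolic groups, where $\alpha=3/2$ by work of S.~Gou\"ezel and S.~Lalley \cite{GouezelLalley,Gouezel}. It fails in general: D.~Cartwright \cite{Cartwright} found walks with exponents $3/2$ and $d/2$ on $\Z^d*\Z^d$ for $d\geq 5$. E.~Candellero and L.~Gilch \cite{CandelleroGilch} showed that a free product of lattices can carry any finite number of exponents.

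For relatively hyperbolic groups, M.~Dussaule \cite{Dussaule} proved that $\alpha=3/2$ when the walk is not spectrally degenerate, which extends a theorem of W.~Woess on free products \cite{Woess86}. With M.~Peign\'e and S.~Tapie, he then studied degenerate walks when the parabolic subgroups are virtually abelian. They obtained the exponents $d/2$ for convergent walks \cite{DPT1}, and the factors $n^{-5/3}$ and $n^{-3/2}(\log n)^{-1/2}$ at a phase transition in free products \cite{DPT2}.

All these exponents are rational, and they change with the measure only by jumping from one regime to another. We show that neither feature is general.

\begin{theorem}\label{thmexponents}
For a real number $\alpha$, the following are equivalent.
\begin{enumerate}
\item Some standard walk on a non-amenable group has critical exponent $\alpha$.
\item Some standard walk on a non-elementary relatively hyperbolic group has critical exponent $\alpha$.
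\item $\alpha\geq 3/2$.
\end{enumerate}
\end{theorem}

Together with the amenable case, this settles the first question.

\begin{corollary}
The set of critical exponents of standard walks on infinite groups is $\{1/2,1\}\cup[3/2,\infty)$.
\end{corollary}

Our construction also prescribes the corrections to a pure power. Say that a function $f$ is \emph{realized} if $p_n(e,e)\sim CR^{-n}f(n)$ for some standard walk on a non-amenable group.

\begin{theorem}\label{thmprofiles}
\leavevmode
\begin{enumerate}
\item Every regularly varying function of index $-\alpha$, with $\alpha>3/2$ and $\alpha\neq 2$, is realized. If $\alpha>2$, the measure can be taken uniform on its support.
\item The function $n^{-\alpha}(\log n)^{\kappa}$ is realized if and only if either $\alpha>3/2$, or $\alpha=3/2$ and $\kappa\leq 0$.
\end{enumerate}
\end{theorem}

The groups used for these results depend on $\alpha$ and are defined by infinitely many relations. To address the second question, we use a different and completely explicit group. Consider the commuting matrices of $\mathrm{SL}_3(\Z)$
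\begin{equation}\label{matrices}
M_1=\begin{pmatrix}0&1&0\\1&0&1\\0&1&-1\end{pmatrix},\qquad M_2=M_1^2-2,\qquad M_3=M_2^2-2.
\end{equation}
Let $\Gamma_0=\Z^3\rtimes(\Z^5*\F_3)$, where $\Z^5$ acts trivially and the free generators $t_1,t_2,t_3$ of $\F_3$ act by $M_1,M_2,M_3$. This group is finitely presented. For $b,\eta>0$, give weight $1$ to $e$ and to the standard generators of $\Z^5$, weight $b$ to the $t_i$, and weight $\eta$ to the standard generators of $\Z^3$. Give the same weights to the inverses, and normalize to get a probability measure $\mu_{b,\eta}$.

\begin{theorem}\label{thmcontinuum}
For every real $\alpha>4$, there exists $b>0$ such that for all small enough $\eta>0$, the $\mu_{b,\eta}$-random walk on $\Gamma_0$ satisfies
$$p_n(e,e)\sim CR^{-n}n^{-\alpha}.$$
Every $\alpha>4$ is also the critical exponent of a standard walk on the finitely presented relatively hyperbolic group $\Gamma_0*\Z$.
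\end{theorem}

The exponent is an analytic function of $b$, given by (\ref{gamma}) and (\ref{beta}) below. Continuously varying exponents are familiar for walks killed outside a cone \cite{DenisovWachtel}. For finitely supported walks on groups, we know of no earlier example with an irrational exponent. We do not know whether every $\alpha\in(3/2,4)$ occurs on a finitely presented group.

\medskip
We now describe the proofs. If infinite support is allowed, unusual exponents are easy to find. A symmetric walk on $\Z$ whose jumps have a tail of order $t^{-\beta}$, with $\beta<2$, has return probabilities of order $n^{-1/\beta}$. We simulate such jumps with a finitely supported measure. In a free product, the excursions into a factor can have exponentially decaying lengths, even at the spectral radius. If an excursion of length $\ell$ can move the walk by an amount exponential in $\ell$ along a distorted abelian subgroup, the displacement has a polynomial tail. This balance of two exponential rates is the mechanism behind the theorems of H.~Kesten \cite{Kesten} and C.~Goldie \cite{Goldie} on random recursions.

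In the first construction, the distorted subgroup is central. We impose relations $r_i=z^{c_i}$, where the $r_i$ are small cancellation words, in the spirit of A.~Ol'shanskii's constructions of distorted subgroups \cite{Olshanskii}. We choose the integers $c_i$ in terms of the random walk on the quotient by $\langle z\rangle$, so as to get an exact tail. This gives the exponent $3/2+1/\beta$, hence every $\alpha>2$. To go below $2$, we take a free product at its phase transition, as in \cite{DPT2}. This changes an exponent $\alpha\in(2,3)$ into $\alpha/(\alpha-1)$.

In $\Gamma_0$, the heuristic is that a long loop stays close to a single coset of $\Z^3\times\Z^5$. Its short excursions through the letters $t_i$ produce heavy-tailed jumps in $\Z^3$, whose index $\beta$ depends on $b$. The exponent is $5/2+3/\beta$. For the proof, we derive a non-linear equation for the Fourier transform of the Green function, and we study it with the renewal theorem.

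\subsection{Organization of the paper}
Section~\ref{Sectionbackground} reduces local limit theorems to asymptotics of the Green function, and describes the effect of adding free generators. Section~\ref{Sectioncentral} constructs the central extensions. Section~\ref{Sectionfp}, which is independent of Section~\ref{Sectioncentral}, treats the group $\Gamma_0$. In Section~\ref{Sectionproofs}, we include a short proof that $\alpha\geq3/2$ is necessary and we deduce the three theorems.

\section{Some background}\label{Sectionbackground}

We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$. We write
$$f\approx g\quad\text{if $f/g$ converges to a limit in $(0,\infty)$.}$$
Our reference for regular variation is \cite{BGT}. A regularly varying function of non-zero index is equivalent to a continuous strictly monotone one. It thus has an asymptotic inverse, which is regularly varying with the reciprocal index.

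\subsection{Profiles}

\begin{lemma}\label{Karamata}
Let $\tau$ be a finite measure on $[0,\infty)$, let $f$ be regularly varying at infinity with index $-\alpha<0$, and let $p>\alpha$. The following are equivalent.
\begin{enumerate}
\item $\tau([0,\epsilon])\approx f(1/\epsilon)$ as $\epsilon\to0$.
\item $\hat\tau(t):=\int \mathrm{e}^{-tx}d\tau(x)\approx f(t)$ as $t\to\infty$.
\item $\int(\epsilon+x)^{-p}d\tau(x)\approx\epsilon^{-p}f(1/\epsilon)$ as $\epsilon\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements are equivalent by Karamata's Tauberian theorem \cite[Section~1.7]{BGT}. Up to a constant, the third integral is the Laplace transform of $t^{p-1}\hat\tau(t)$ at $\epsilon$. By the same theorem, the third statement is equivalent to $\int_0^Tt^{p-1}\hat\tau(t)dt\approx T^pf(T)$. In the variable $t^p$ the integrand is monotone, so this is equivalent to the second statement by the monotone density theorem.
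\end{proof}

It is convenient not to normalize measures. A \emph{weight} on $\Gamma$ is a symmetric function $\mu\geq0$ whose support is a finite generating set. Let $P(x,y)=\mu(x^{-1}y)$, let $\rho$ be the norm of $P$ on $\ell^2(\Gamma)$, and let $\sigma$ be its spectral measure at $\delta_e$. For $\lambda>\rho$, we use the Green function in the form
$$G(\lambda)=(\lambda-P)^{-1}(e,e)=\sum_{n\geq0}P^n(e,e)\lambda^{-n-1}=\int\frac{d\sigma(x)}{\lambda-x}.$$
We add the group as a subscript when needed. Recall that $\rho=\limsup P^n(e,e)^{1/n}$. By Pringsheim's theorem, $\rho$ is the largest real singularity of $G$.

\begin{definition}
Let $f$ be regularly varying with index $-\alpha<0$. A weight has \emph{profile} $f$ if $\sigma([\rho-\epsilon,\rho])\approx f(1/\epsilon)$ as $\epsilon\to0$.
\end{definition}

By Lemma~\ref{Karamata}, for any given integer $j>\alpha-1$, this is equivalent to
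\begin{equation}\label{criterion}
|G^{(j)}(\rho+\epsilon)|\approx\epsilon^{-j-1}f(1/\epsilon).
\end{equation}

\begin{lemma}\label{profiletoLLT}
If $\mu$ has profile $f$, the probability measure proportional to $\delta_e+\mu$ defines a standard walk with $p_n(e,e)\sim CR^{-n}f(n)$.
\end{lemma}

\begin{proof}
We have $(1+P)^n(e,e)=\int(1+x)^nd\sigma(x)$, and $\sigma$ is supported in $[-\rho,\rho]$. The contribution of $x<0$ is exponentially smaller than $(1+\rho)^n$. For $x\geq0$, apply Lemma~\ref{Karamata} to the image of $\sigma$ under $x\mapsto\log\frac{1+\rho}{1+x}$.
\end{proof}

\subsection{Adding free generators}
Let $A$ be a group and let $\Lambda=A*\F_k$. Let $\mathcal T$ consist of the $k$ free generators and their inverses. For $b>0$, set
$$\psi(g,g')=\frac{\sqrt{1+4b^2gg'}-1}{2g},\qquad \cR(g)=2k\,\psi(g,g).$$
The next lemma is a variant of the classical formula for free products \cite[Section~9]{Woess}. We need it for operators that are not invariant under $\Lambda$.

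\begin{lemma}\label{Schur}
Let $Q$ be a bounded self-adjoint operator on $\ell^2(\Lambda)$. Assume that $|Q(x,xt)|=b$ for $x\in\Lambda$ and $t\in\mathcal T$, and that all other entries between distinct left cosets of $A$ vanish. Let $Q_A$ be the block of $Q$ on $\ell^2(A)$. For large $\lambda$, set $g(x)=(\lambda-Q)^{-1}(x,x)$, and assume that $g(x)=g(e)$ and $g(xt)=g(t)$ for all $x\in A$ and $t\in\mathcal T$. Then
$$g(e)=(\omega-Q_A)^{-1}(e,e),\qquad\text{where }\ \omega=\lambda-\sum_{t\in\mathcal T}\psi(g(e),g(t)).$$
\end{lemma}

\begin{proof}
Removing the edge $\{x,xt\}$ from the graph of $Q$ separates $x$ from $xt$. Let $m$ and $m'$ be the diagonal entries of the resolvent at $x$ and $xt$ after this removal. Decomposing paths at their crossings of the edge gives
$$g(x)=\frac{m}{1-b^2mm'},\qquad g(xt)=\frac{m'}{1-b^2mm'}.$$
It follows that $\psi(g(x),g(xt))=b^2m'$, which is the total weight of the excursions from $x$ through this edge. The block of $(\lambda-Q)^{-1}$ on $\ell^2(A)$ is therefore $(\lambda-Q_A-\Sigma)^{-1}$, where $\Sigma$ is multiplication by $\sum_t\psi(g(x),g(xt))$. This function is constant on $A$.
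\end{proof}

Fix a weight on an infinite group $A$, and extend it to $\Lambda$ by giving weight $b$ to each element of $\mathcal T$. For $\omega>\rho_A$, set $\phi(\omega)=\omega+\cR(G_A(\omega))$. For large $\omega$, the lemma gives
\begin{equation}\label{subordination}
G_\Lambda(\phi(\omega))=G_A(\omega).
\end{equation}
A direct computation shows that $\cR'(g)=kg^{-2}(1-(1+4b^2g^2)^{-1/2})>0$, so that
\begin{equation}\label{phiprime}
\phi'=1-k\,\frac{|G_A'|}{G_A^2}\left(1-\frac1{\sqrt{1+4b^2G_A^2}}\right).
\end{equation}
The Cauchy--Schwarz inequality gives $|G_A'|>G_A^2$ and $G_AG_A''\geq2(G_A')^2$. Thus $|G_A'|/G_A^2$ is larger than $1$ and non-increasing. Hence $\phi''>0$, and $\phi'$ tends to $1$ at infinity. Let $\omega_0\geq\rho_A$ be the point where $\phi$ is minimal. The function $G_A\circ\phi^{-1}$ is analytic on $(\phi(\omega_0),\infty)$. Therefore $\rho_\Lambda\leq\phi(\omega_0)$, and (\ref{subordination}) holds for all $\omega>\omega_0$.

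If $G_A'(\rho_A)$ is finite, (\ref{phiprime}) shows that there is a unique $b_c>0$ for which $\phi'(\rho_A)=0$. For $b<b_c$ we have $\phi'(\rho_A)>0$. The following proposition follows the analysis of these two regimes in \cite{CandelleroGilch} and \cite{DPT2}.

\begin{proposition}\label{freeproduct}
\leavevmode
\begin{enumerate}
\item Suppose that $A$ has a profile $f$ of index $-\alpha<-2$ and that $b<b_c$. Then $\rho_\Lambda=\phi(\rho_A)$ and $\Lambda$ has profile $f$.
\item Suppose that $S(h)=G_A''(\rho_A+h)$ is integrable near $0$ and tends to infinity as $h\to0$. Let $b=b_c$, and put $S_1(h)=\int_0^hS$ and $\epsilon=\phi(\rho_A+h)-\phi(\rho_A)$. Then $\rho_\Lambda=\phi(\rho_A)$ and, as $h\to 0$,
$$\epsilon\approx\int_0^hS_1,\qquad G_\Lambda''(\rho_\Lambda+\epsilon)\approx\frac{S(h)}{S_1(h)^3}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases $G_A'(\rho_A)$ is finite and $\omega_0=\rho_A$.

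In the first case, let $j\geq2$ be the least integer larger than $\alpha-1$. The derivatives of $G_A$ of order less than $j$ at $\rho_A+h$ are $O(h^{-\delta})$ for every $\delta>0$. Since $\phi'$ is bounded below, the same holds for the corresponding derivatives of $\phi$ and $G_\Lambda$. We also have $\phi^{(j)}=\cR'(G_A)G_A^{(j)}+O(h^{-\delta})$ and $1-(G_\Lambda'\circ\phi)\cR'(G_A)=1/\phi'$. Differentiating (\ref{subordination}) $j$ times thus gives
$$G_\Lambda^{(j)}\circ\phi=(\phi')^{-j-1}G_A^{(j)}+O(h^{-\delta}).$$
The main term is regularly varying with index $\alpha-1-j<0$. So $G_\Lambda$ is singular at $\phi(\rho_A)$, and (\ref{criterion}) gives the profile.

In the second case, $\phi''=\cR'(G_A)G_A''+O(1)\approx S$ and $\phi'(\rho_A)=0$. Hence $\phi'\approx S_1$, and one more integration gives the estimate of $\epsilon$. Differentiating (\ref{subordination}) twice, we find
$$G_\Lambda''\circ\phi=\frac{G_A''-\cR''(G_A)(G_A')^3}{(\phi')^3}\approx\frac{S}{S_1^3}.$$
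This tends to infinity, so again $\rho_\Lambda=\phi(\rho_A)$.
\end{proof}

\section{Central extensions with a prescribed profile}\label{Sectioncentral}

This section is devoted to the following result.

\begin{theorem}\label{thmcentral}
Let $f$ be regularly varying with index $-\alpha<-2$, or let $f(n)=n^{-2}(\log n)^\kappa$ with $\kappa<0$. There is a non-amenable group with a finite symmetric generating set whose indicator function has profile $f$.
\end{theorem}

\subsection{A small cancellation group}
Take letters $a_0,a_1,x_1,\dots,x_{100}$. With their inverses, they form an alphabet of size $d=204$. To each non-empty positive word $v$ in $a_0,a_1$, associate the relator
$$x_1v\,x_2v\cdots x_{100}v.$$
Enumerate these relators as $r_1,r_2,\dots$ so that their lengths $\ell_i$ are non-decreasing, and let $L$ be the group they define. A cyclic subword that contains two of the letters $x_j$ determines both the relator and its own position in it. A piece of the relator above thus has length at most $2|v|+1$. So the presentation satisfies the condition $C'(1/50)$, and no relator is a proper power.

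We use two standard consequences of small cancellation, see \cite[Chapter~V]{LyndonSchupp} and \cite{McCammondWise}. First, in a reduced van Kampen diagram, every face is bounded by a simple closed curve, and two faces that share an edge meet along a single arc, labelled by a piece. Second, the presentation complex is aspherical. Consequently, if a word $w$ is trivial in $L$, the signed number $n_i(w)$ of faces labelled $r_i^{\pm1}$ is the same in all diagrams for $w$. The $n_i$ are conjugation-invariant homomorphisms on the normal closure of the relators, and $n_i(r_j)=\delta_{ij}$.

Words are not assumed to be freely reduced in what follows.

\begin{lemma}\label{diagram}
Consider a reduced diagram for a word $w$, with a face $\Pi$ labelled $r_i^{\pm1}$. Let $\Sigma$ be the sum of the perimeters of the other faces, and let $j=|w|-\ell_i$. Then $\Sigma\leq2j$. Moreover, deleting at most $j$ letters from some cyclic permutation of $r_i^{\pm1}$ gives a subsequence of $w$.
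\end{lemma}

\begin{proof}
The adjacency graph of the faces other than $\Pi$ is planar and simple. We can thus order these faces so that each has at most five later neighbours. Put $\Pi$ last, and charge each inner arc to the earlier of its two faces. Each face other than $\Pi$ is charged at most six pieces, and $\Pi$ is charged none. There are therefore at most $6\Sigma/50$ inner edges, and
$$|w|\geq\ell_i+\Sigma-12\Sigma/50\geq\ell_i+\Sigma/2.$$
At most $\Sigma/50\leq j$ edges of $\Pi$ are inner edges. By planarity, the boundary cycle of the diagram runs through the remaining edges of $\Pi$ in their cyclic order.
\end{proof}

\subsection{Prescribing the tail}
Fix $s_0>0$ so small that every $s\in(0,s_0]$ satisfies
\begin{equation}\label{small}
ds\leq s^{0.95}\leq1/2,\qquad (1+\zeta)^3<2^{1/100},\quad\text{where }\zeta=(d^2s)^{1/3}.
\end{equation}
Given such an $s$, let $\m$ be the finite measure that gives mass $s^{|w|}$ to each word $w$ that is trivial in $L$. Given integers $c_i$, set
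$$X(w)=\sum_ic_in_i(w).$$

\begin{proposition}\label{tail}
Let $T$ be regularly varying at infinity with index $-\beta<0$. One can choose the $c_i$ so that $\m(|X|>t)\sim T(t)$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $I(w)$ be the largest $i$ with $n_i(w)\neq0$, and $I(w)=0$ if there is none. Put $Q_i=\m(I\geq i)$. We have $I(r_i)=i$, and $I(w)\geq i$ implies $|w|\geq\ell_i$ by Lemma~\ref{diagram}. Therefore
\begin{equation}\label{Qbounds}
s^{\ell_i}\leq Q_i\leq2(ds)^{\ell_i}\leq2s^{0.95\ell_i}.
\end{equation}

\textit{Step 1: $Q_{i+1}/Q_i$ tends to $1$.}
Write $\ell=\ell_i$. Let $w$ be a word of length $\ell+j$ with $n_i(w)\neq0$ and $j\leq\ell$. By Lemma~\ref{diagram}, $w$ is obtained from one of $2\ell$ words by deleting $j$ letters and then inserting $2j$ letters. The words of length more than $2\ell$ have total mass at most $2(ds)^{2\ell}\leq2s^\ell$. Hence
$$Q_i-Q_{i+1}\leq2s^\ell+2\ell s^\ell\sum_{j\leq\ell}\binom{\ell}{j}\binom{2\ell}{2j}\zeta^{3j}\leq4\ell(1+\zeta)^{3\ell}s^\ell.$$
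On the other hand, there are $2^{\ell/100}$ relators of length $\ell+100$, so $Q_{i+1}\geq2^{\ell/100}s^{\ell+100}$. The claim follows from (\ref{small}).

\textit{Step 2: choice of the $c_i$.}
Let $\Theta$ be a positive increasing asymptotic inverse of $1/T$. Set $c_i=\lceil\Theta(1/Q_i)\rceil$ and $c_0=0$. This sequence is non-decreasing and unbounded, and $c_{i+1}/c_i\to1$ by Step 1. If $i(t)$ is the first index with $c_i>t$, then $c_{i(t)}\sim t$, and so
\begin{equation}\label{tailcI}
\m(c_I>t)=Q_{i(t)}\sim T(t).
\end{equation}
Since $\Theta(t)=t^{1/\beta+o(1)}$, (\ref{Qbounds}) also gives
\begin{equation}\label{cbounds}
s^{-0.9\ell_i/\beta}\lesssim c_i\lesssim s^{-1.01\ell_i/\beta}.
\end{equation}

\textit{Step 3: comparison of $|X|$ and $c_I$.}
Both vanish when $I=0$. Call a word with $I\geq1$ short if $|w|\leq1.1\ell_I$, and long otherwise. By Lemma~\ref{diagram}, a reduced diagram for a short word has one face labelled $r_I^{\pm1}$, and its other faces have total perimeter at most $0.2\ell_I$. By (\ref{cbounds}),
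$$\big||X|-c_I\big|\lesssim\ell_I\,s^{-0.21\ell_I/\beta}=o(c_I)$$
as $I\to\infty$, uniformly over short words.

A reduced diagram for a long word has at most $2|w|$ faces. Thus both $|X|$ and $c_I$ are at most
$$Y(w):=2|w|c_I\lesssim|w|\,s^{-0.92|w|/\beta}.$$
The words of length $n$ have total mass at most $s^{0.95n}$, and $1.02\times0.92<0.95$. So $Y^{1.02\beta}$ is integrable over the long words. The long words with $Y>t$ thus have mass $O(t^{-1.02\beta})=o(T(t))$. The proposition now follows from (\ref{tailcI}) and the regular variation of $T$.
\end{proof}

\subsection{Asymptotic of the Green function}
Give weight $1$ to each of the $d$ letters. Let $\Lambda=L*\F_k$, with $b=1$, and keep the notation $\phi$, $\omega_0$ of Section~\ref{Sectionbackground}. By (\ref{phiprime}), we can fix $k\geq 2$ so large that $\phi'(1/s_0)<0$. Then $\omega_0>1/s_0\geq 2d$, $\phi'(\omega_0)=0$ and $\phi''(\omega_0)>0$. From now on, $s=1/\omega_0$. None of these choices involves the $c_i$.

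Given integers $c_i$, define
$$\Gamma=\big\langle a_0,a_1,x_1,\dots,x_{100},t_1,\dots,t_k,z\ \big|\ z\text{ is central},\ r_i=z^{c_i}\text{ for }i\geq1\big\rangle.$$
The quotient by $\langle z\rangle$ is $\Lambda$, so $\Gamma$ is non-amenable. The presentation of $\Lambda$ is again aspherical, so $X$ extends to a conjugation-invariant homomorphism on the kernel $N$ of the map from the free group $\F_{102+k}$ onto $\Lambda$. The group $\Gamma$ is the quotient of $\F_{102+k}\times\langle z\rangle$ by the normal subgroup $\{(w,z^{-X(w)}):w\in N\}$. In particular $z$ has infinite order. We give weight $1$ to all the listed generators of $\Gamma$, including $z$, and to their inverses. Set
$$u(\theta)=\int(1-\cos\theta X)\,d\m.$$

\begin{proposition}\label{edge}
Suppose that $u$ is regularly varying at $0^+$ with index $\beta\in(0,2]$ and that $\theta^2=o(u(\theta))$. Let $u^{-1}$ be an asymptotic inverse of $u$. Then $\Gamma$ has profile $n^{-3/2}u^{-1}(1/n)$.
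\end{proposition}

\begin{proof}
Take the Fourier transform along $\langle z\rangle$. The operator $P$ becomes the family $P_\theta+2\cos\theta$ acting on $\ell^2(\Lambda)$. Here $P_\theta$ is the adjacency operator of $\Lambda$, with its entries multiplied by complex numbers of modulus one. In particular $\|P_\theta\|\leq\rho_\Lambda\leq\rho_0$, where $\rho_0=\phi(\omega_0)$. Since $z$ is central, the resolvent of $P_\theta$ has a constant diagonal $G_\theta$, and
\begin{equation}\label{Fourier}
G_\Gamma(\lambda)=\frac1{2\pi}\int_{-\pi}^\pi G_\theta(\lambda-2\cos\theta)\,d\theta\qquad(\lambda>\rho_0+2).
\end{equation}
The resolvent of the block of $P_\theta$ on $\ell^2(L)$ has diagonal
$$K_\theta(\omega)=\sum_{w=_Le}\cos(\theta X(w))\,\omega^{-|w|-1}.$$
Set $\phi_\theta(\omega)=\omega+\cR(K_\theta(\omega))$, so that $\phi_0=\phi$. By Lemma~\ref{Schur}, $G_\theta\circ\phi_\theta=K_\theta$ for large $\omega$.

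The difference $K_0-K_\theta$ is a power series in $1/\omega$ with non-negative coefficients. It equals $s\,u(\theta)$ at $\omega_0$ and it is at most $1$ at $2d$. Put $\omega_1=\omega_0^{3/4}(2d)^{1/4}<\omega_0$. H\"older's inequality gives $|K_0-K_\theta|\leq u(\theta)^{3/4}$ for all complex $\omega$ with $|\omega|\geq\omega_1$. On this domain $|K_\theta|\leq1/d$, while $\cR$ is holomorphic on $\{|g|<1/2\}$. So $\phi_\theta-\phi_0=O(u^{3/4})$ there. By Cauchy's estimates, the same bound holds for the derivatives on any slightly smaller domain.

For small $\theta$, the function $\phi_\theta$ thus has a non-degenerate real critical point $\omega_\theta=\omega_0+O(u^{3/4})$, and $\phi_\theta'>0$ on $(\omega_\theta,\infty)$. The critical value is
$$\rho_\theta:=\phi_\theta(\omega_\theta)=\phi_\theta(\omega_0)+O(u^{3/2})=\rho_0-\cR'(K_0(\omega_0))\,s\,u(\theta)+O(u^{3/2}).$$
It follows that
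$$E(\theta):=\rho_0-\rho_\theta+2-2\cos\theta\approx u(\theta).$$

By analytic continuation, $G_\theta=K_\theta\circ\phi_\theta^{-1}$ on $(\rho_0,\infty)$. Near $\omega_\theta$, a square root of $\phi_\theta-\rho_\theta$ is a holomorphic coordinate. Hence $G_\theta(\lambda)=\Phi_\theta(\sqrt{\lambda-\rho_\theta})$ for $\lambda$ near $\rho_0$, where the $\Phi_\theta$ are holomorphic on a fixed disc and converge uniformly to $\Phi_0$ as $\theta\to0$. Also $\Phi_0'(0)\neq0$, because $K_0'(\omega_0)\neq0$. For each $j\geq1$, there is therefore $C_j\neq0$ such that, as $(\epsilon,\theta)\to(0,0)$,
$$G_\theta^{(j)}(\rho_0+2+\epsilon-2\cos\theta)\sim C_j\,(\epsilon+E(\theta))^{1/2-j}.$$
When $\theta\in[-\pi,\pi]$ stays away from $0$, the left-hand side is bounded, since $\|P_\theta\|\leq\rho_0$.

The set of small $\theta$ with $E(\theta)\leq\epsilon$ has measure $\approx u^{-1}(\epsilon)$. Take $j>1/2+1/\beta$. Then (\ref{Fourier}) and Lemma~\ref{Karamata} give
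$$|G_\Gamma^{(j)}(\rho_0+2+\epsilon)|\approx\epsilon^{1/2-j}u^{-1}(\epsilon).$$
This tends to infinity, so $\rho_\Gamma=\rho_0+2$, and we conclude with (\ref{criterion}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcentral}]
We use the following Abelian theorem of Pitman \cite{Pitman}. Suppose that $\m(|X|>t)\sim T(t)$, with $T$ locally bounded and regularly varying of index $-\beta$. Then, as $\theta\to0^+$,
$$u(\theta)\approx T(1/\theta)\ \text{ if }0<\beta<2,\qquad u(\theta)\approx\theta^2\int_0^{1/\theta}tT(t)\,dt\ \text{ if }\beta=2.$$
Let $f$ have index $-\alpha<-2$. The function $\epsilon\mapsto\epsilon^{-3/2}f(1/\epsilon)$ has index $\alpha-3/2>1/2$ at $0$. Let $u_0$ be an asymptotic inverse of it, and apply Proposition~\ref{tail} with $T(t)\sim u_0(1/t)$. Then $u\approx u_0$, and Proposition~\ref{edge} gives the profile $f$.

For $f(n)=n^{-2}(\log n)^\kappa$ with $\kappa<0$, take $T(t)\sim t^{-2}(\log t)^{-2\kappa-1}$. Then $u(\theta)\approx\theta^2|\log\theta|^{-2\kappa}$ and $u^{-1}(\epsilon)\approx\epsilon^{1/2}|\log\epsilon|^\kappa$, and Proposition~\ref{edge} applies again.
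\end{proof}

\section{A continuum of exponents on a finitely presented group}\label{Sectionfp}

We turn to $\Gamma_0=\Z^3\rtimes\Lambda$, where now $\Lambda=A*\F_3$ and $A=\Z^5$. We use the weights $1$, $b$, $\eta$ of the introduction, but with no mass at $e$.

\subsection{The value of the exponent}
The matrix $M_1$ is symmetric, with characteristic polynomial $x^3+x^2-2x-1$. Its eigenvalues are $\xi_j=2\cos(2^j\pi/7)$ for $j=1,2,3$. With indices modulo $3$, they satisfy $\xi_{j+1}=\xi_j^2-2$ and $\xi_1\xi_2\xi_3=1$. Throughout this section, $\theta_1,\theta_2,\theta_3$ denote the coordinates of $\theta\in\R^3$ in an orthonormal eigenbasis. By (\ref{matrices}), $M_i$ multiplies $\theta_j$ by $\xi_{i+j-1}$.

Put $l_j=\log|\xi_j|$. These numbers are distinct and non-zero, and $l_1/l_2$ is irrational. Indeed, suppose that $\xi_1^{2p}=\xi_2^{2q}$ with non-zero integers $p,q$. The Galois automorphism $\xi_j\mapsto\xi_{j+1}$ gives $pl_j=ql_{j+1}$ for all $j$. Then $p^3=q^3$ and $l_1=l_2$, which is false.

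Let $\cM=\{M_1^{\pm1},M_2^{\pm1},M_3^{\pm1}\}$ and define
$$\cS F=\frac16\sum_{M\in\cM}F\circ M,\qquad\Xi(p)=\frac13\sum_{j=1}^3\cosh(pl_j),\qquad U_p(\theta)=\sum_{j=1}^3|\theta_j|^p.$$
Since $l_1+l_2+l_3=0$, we have for $p>0$ and $i\neq j$
\begin{equation}\label{eigenfunctions}
\cS U_p=\Xi(p)U_p,\qquad\cS|\theta_i\theta_j|^p=\Xi(p)|\theta_i\theta_j|^p.
\end{equation}

The lattice $A$ has $\rho_A=10$ and profile $n^{-5/2}$. Set
$$g_*=G_A(10),\qquad\chi=|G_A'(10)|/g_*^2,\qquad\nu=\sqrt{1+4b^2g_*^2},$$
and
\begin{equation}\label{gamma}
\gamma=\frac{3(\nu^2-1)}{2\nu/\chi+3(\nu-1)^2}.
\end{equation}
The inequality $\gamma<1$ is equivalent to $3\chi(1-1/\nu)<1$, which by (\ref{phiprime}) means $b<b_c$. Moreover $\gamma$ tends to $0$ as $b\to0$ and to $1$ as $b\to b_c$. For $b<b_c$, define $\beta>0$ and $\alpha$ by
\begin{equation}\label{beta}
\gamma\,\Xi(\beta)=1,\qquad\alpha=\frac52+\frac3\beta.
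\end{equation}
As $b$ ranges over $(0,b_c)$, the number $\beta$ takes every positive value.

\begin{theorem}\label{thmfp}
Let $b<b_c$ be such that $\beta<2$. For all small enough $\eta>0$, the group $\Gamma_0$ has profile $n^{-\alpha}$.
\end{theorem}

We fix such a $b$ for the rest of this section.

\subsection{An equation for the Green function}
Let $\T^3=\R^3/2\pi\Z^3$, with its Haar probability measure. We also view functions on $\T^3$ as periodic functions on $\R^3$. Let $V(\theta)=2\sum_i\cos\langle\theta,e_i\rangle$, where $(e_i)$ is the standard basis of $\Z^3$. The function $v=6-V$ is comparable to the square of the distance to $2\pi\Z^3$.

The Fourier transform along $\Z^3$ turns $P$ into the family of operators
$$(P_\theta F)(x)=(P_\Lambda F)(x)+\eta V(M(x)\theta)F(x)$$
on $\ell^2(\Lambda)$, where $M(x)$ is the symmetric matrix by which $x$ acts. For $\epsilon>0$, put
$$\lambda=\rho_\Lambda+6\eta+\epsilon,\qquad g(\theta)=(\lambda-P_\theta)^{-1}(e,e),\qquad y_\epsilon=g_*-g.$$
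The function $y_\epsilon$ is even and continuous on $\T^3$, it depends analytically on $\epsilon$, and
\begin{equation}\label{Greenintegral}
G_{\Gamma_0}(\lambda)=g_*-\int_{\T^3}y_\epsilon.
\end{equation}
Proposition~\ref{freeproduct} gives $\rho_\Lambda=10+6\psi(g_*,g_*)$ and $G_\Lambda(\rho_\Lambda)=g_*$. As self-adjoint operators, $P_\Lambda-6\eta\leq P_\theta\leq P_\Lambda+6\eta$. Hence
\begin{equation}\label{ysmall}
0<y_\epsilon\leq g_*-G_\Lambda(\rho_\Lambda+12\eta+\epsilon)<g_*.
\end{equation}

Define $H$ on $[0,g_*)$ by $G_A(10+H(y))=g_*-y$. This function is $C^1$, it is analytic for $y>0$, and $H(0)=0$, $H'(0)=1/(\chi g_*^2)$. For $j\geq2$, there is $h_j\neq0$ such that
\begin{equation}\label{Hderivatives}
H^{(j)}(y)\sim h_j\,y^{3/2-j}\qquad(y\to0).
\end{equation}
This follows by induction from (\ref{criterion}) for $A$, since differentiating the definition $j$ times gives $G_A'H^{(j)}+G_A^{(j)}(H')^j=O(y^{2-j})$.

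The diagonal entry of $(\lambda-P_\theta)^{-1}$ at $x$ is $g(M(x)\theta)$. Since $A$ acts trivially, Lemma~\ref{Schur} applies, with $Q_A=P_A+\eta V(\theta)$. It shows that $y=y_\epsilon$ satisfies
\begin{equation}\label{mainequation}
H(y)+\sum_{M\in\cM}\big[\psi(g_*-y,\,g_*-y\circ M)-\psi(g_*,g_*)\big]=\epsilon+\eta v
\end{equation}
for large $\epsilon$. By (\ref{ysmall}) and analytic continuation, this holds for every $\epsilon>0$.

At $(g_*,g_*)$, the partial derivatives of $\psi$ are
$$\partial_1\psi=-\frac{(\nu-1)^2}{4g_*^2\nu},\qquad\partial_2\psi=\frac{\nu^2-1}{4g_*^2\nu}.$$
The linearization at $y=0$ of the left-hand side of (\ref{mainequation}) is therefore
$$\cL=a(1-\gamma\cS),\qquad a=H'(0)-6\partial_1\psi>0,$$
with $\gamma$ as in (\ref{gamma}). The matrices in $\cM$ preserve the Haar measure. So $\cL$ is invertible on $C(\T^3)$ and on every $L^p(\T^3)$, and its inverse has norm at most $1/(a(1-\gamma))$.

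From now on $0<\epsilon\leq\eta$. By (\ref{ysmall}), we can make $\|y_\epsilon\|_\infty$ as small as we wish by decreasing $\eta$. Let $\cL_\epsilon$ be the linearization at $y_\epsilon$. It has the form $F\mapsto a_\epsilon F-\sum_Ma_{\epsilon,M}\,F\circ M$, with coefficients uniformly close to those of $\cL$. For small $\eta$, the Neumann series shows that $\cL_\epsilon$ and its adjoint are invertible on all the spaces above, with uniformly bounded inverses. It also shows that the functions
$$y':=\partial_\epsilon y_\epsilon=\cL_\epsilon^{-1}1,\qquad J_\epsilon:=(\cL_\epsilon^*)^{-1}1$$
are uniformly close to the positive constant $1/(a(1-\gamma))$.

In particular $y_\epsilon$ converges uniformly as $\epsilon\to0$. Its limit $y_0\geq0$ is continuous and even, and solves (\ref{mainequation}) with $\epsilon=0$. The coefficients of $\cL_\epsilon$ then converge uniformly too, so $y'$ and $J_\epsilon$ extend continuously to $[0,\eta]\times\T^3$. Integrating $y'$, we obtain a constant $c>0$ such that
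\begin{equation}\label{yepsilon}
y_\epsilon\asymp\epsilon+y_0,\qquad y_\epsilon(\theta)\sim c\epsilon+y_0(\theta)\quad\text{as }(\epsilon,\theta)\to(0,0).
\end{equation}

\subsection{The solution at the spectral radius}
We now show that $y_0$ vanishes to order exactly $\beta$ at the origin. We begin with the linear equation.

\begin{lemma}\label{renewal}
Let $F$ be an even, bounded and uniformly continuous function on $\R^3$, with $|F(\theta)|\lesssim|\theta|^{\beta+\delta}$ for some $\delta>0$. There are real numbers $C_1,C_2,C_3$ such that, as $\theta\to0$,
$$\sum_{n\geq0}\gamma^n\cS^nF(\theta)=\sum_{j=1}^3C_j|\theta_j|^\beta+o(|\theta|^\beta).$$
\end{lemma}

\begin{proof}
Suppose first that $F(\theta)=F_j(\theta_j)$ depends on one coordinate. By (\ref{beta}), the masses $\frac\gamma6\mathrm{e}^{\pm\beta l_i}$ at the six points $\pm l_i$ form a probability measure on $\R$. It has positive mean and it is non-arithmetic. Let $(Z_n)$ be the associated random walk, and let $\Psi(t)=\mathrm{e}^{-\beta t}F_j(\mathrm{e}^t)$. For $\theta_j\neq0$,
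$$\sum_n\gamma^n\cS^nF(\theta)=|\theta_j|^\beta\sum_n\mathbb E\,\Psi(\log|\theta_j|+Z_n).$$
The function $\Psi$ is continuous and decays exponentially at both ends, so it is directly Riemann integrable. By the renewal theorem on the line \cite[Section~XI.9]{Feller}, the last sum converges to $\int\Psi/\mathbb EZ_1$ as $\theta_j\to0$. This proves the lemma in this case.

In general, let $F_j$ be the restriction of $F$ to the $j$th axis. Subtracting $\sum_jF_j(\theta_j)$, we may assume that $F$ vanishes on the three axes. Then for every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$|F(\theta)|\leq\varepsilon\sum_j\min\big(1,|\theta_j|^{\beta+\delta/2}\big)+C_\varepsilon\sum_{i<j}|\theta_i\theta_j|^{3\beta/4}.$$
Indeed, the first term suffices in a small ball. Outside this ball it is bounded below, so it also suffices within a small distance of the axes, by uniform continuity. Everywhere else, two coordinates are bounded away from $0$.

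Apply $\sum\gamma^n\cS^n$ to this inequality. The first term contributes $O(\varepsilon|\theta|^\beta)$, by the case already treated. The second contributes $O(C_\varepsilon|\theta|^{3\beta/2})$, by (\ref{eigenfunctions}) and because $\gamma\,\Xi(3\beta/4)<1$. Since $\varepsilon$ is arbitrary, the total is $o(|\theta|^\beta)$.
\end{proof}

\begin{proposition}\label{cusp}
If $\eta$ is small enough, then $y_0>0$ on $\T^3\setminus\{0\}$, and there are $C_1,C_2,C_3>0$ such that $y_0(\theta)\sim\sum_jC_j|\theta_j|^\beta$ as $\theta\to0$.
\end{proposition}

\begin{proof}
By (\ref{Hderivatives}) and (\ref{mainequation}), the function $F=y_0-\gamma\cS y_0$ satisfies
\begin{equation}\label{almostlinear}
\left|F-\frac{\eta v}a\right|\leq C(y_0+\cS y_0)^{3/2},
\end{equation}
where $C$ does not depend on $\eta$.

Fix $p\in(2\beta/3,\beta)$, and $\gamma'\in(\gamma,1)$ with $\gamma'\,\Xi(p)<1$. For small $\eta$, the function $y_0$ is uniformly small, so (\ref{almostlinear}) implies
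$$\frac{\eta v}{2a}\leq y_0\leq\gamma'\cS y_0+\frac{2\eta v}a.$$
The lower bound shows that $y_0>0$ on $\T^3\setminus\{0\}$. Since $p<2$, we have $v\lesssim U_p$ on $\R^3$. Iterating the upper bound and using (\ref{eigenfunctions}), we get $y_0\lesssim U_p$. Then (\ref{almostlinear}) gives $|F|\lesssim|\theta|^{\min(2,3p/2)}$, and this exponent is larger than $\beta$. As $y_0$ is bounded, $y_0=\sum\gamma^n\cS^nF$. Lemma~\ref{renewal} thus gives
$$y_0(\theta)=\sum_jC_j|\theta_j|^\beta+o(|\theta|^\beta).$$

It remains to prove that $C_j>0$. From (\ref{almostlinear}) and $y_0\lesssim U_p$, we obtain near the origin
$$y_0\geq q\,\gamma\cS y_0,\qquad\text{where }q(\theta)=1-C'|\theta|^{p/2}$$
for some $C'>0$. Let $W=U_\beta+U_{\beta+p/4}$. By (\ref{eigenfunctions}), $\gamma\cS W-W$ is a positive multiple of $U_{\beta+p/4}$. So $W\leq q\,\gamma\cS W$ near the origin. Fix a ball $B$ around $0$ on which both inequalities hold and $q>0$. Take it so small that the closure of $B'=\bigcup_{M\in\cM}MB$ contains no non-zero point of $2\pi\Z^3$. There is then $c'>0$ with $c'W\leq y_0$ on $B'\setminus B$. On $B$, we have
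$$c'W-y_0\leq q\,\gamma\cS(c'W-y_0).$$
The supremum over $B$ of the positive part of $c'W-y_0$ is thus at most $\gamma$ times itself, so it is zero. Hence $y_0\geq c'U_\beta$ on $B$, and $C_j\geq c'$.
\end{proof}

By scaling, the set $\{y_0\leq\epsilon\}\subset\T^3$ has measure $\approx\epsilon^{3/\beta}$. Lemma~\ref{Karamata} and (\ref{yepsilon}) then give
\begin{equation}\label{negativemoments}
\int_{\T^3}y_\epsilon^{-q}\approx\epsilon^{3/\beta-q}\qquad\text{for every }q>3/\beta.
\end{equation}
The complement of any fixed neighbourhood of $0$ contributes $O(1)$ to this integral.

\subsection{Asymptotic of the higher derivatives}

\begin{proof}[Proof of Theorem~\ref{thmfp}]
Write $y^{(j)}=\partial_\epsilon^jy_\epsilon$. For $q>0$, let $\cO(q)$ be the set of families $(F_\epsilon)_{0<\epsilon\leq\eta}$ of functions on $\T^3$ such that, for every $p\in[1,\infty)$,
$$\sup_\epsilon\ \|F_\epsilon\|_p\big/\|y_\epsilon^{-q}\|_p<\infty.$$
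Let $\cO(0)$ be the set of uniformly bounded families. These classes increase with $q$. They are preserved by $\cL_\epsilon^{-1}$ and by composition with $M\in\cM$. H\"older's inequality, with exponents $p(q+q')/q$ and $p(q+q')/q'$, gives $\cO(q)\cO(q')\subset\cO(q+q')$.

We know that $y'\in\cO(0)$. We prove by induction on $j\geq2$ that
\begin{equation}\label{induction}
\cL_\epsilon y^{(j)}+H^{(j)}(y)(y')^j\in\cO(j-2),\qquad y^{(j)}\in\cO(j-3/2).
\end{equation}
Differentiate (\ref{mainequation}) $j$ times in $\epsilon$. The right-hand side vanishes. On the left we get $\cL_\epsilon y^{(j)}$, plus terms of the following form: a derivative of order $m\geq2$ of $H$ or $\psi$, multiplied by $m$ factors $y^{(j_1)},\dots,y^{(j_m)}$ with $j_1+\dots+j_m=j$. Some of these factors may be composed with an element of $\cM$. By the induction hypothesis, their product is in $\cO(j-m)$, and it is in $\cO(j-m-1/2)$ if $m<j$. The derivatives of $\psi$ are bounded, and $H^{(m)}(y)\in\cO(m-3/2)$ by (\ref{Hderivatives}). So all these terms are in $\cO(j-2)$, except for $H^{(j)}(y)(y')^j$. This is the first assertion in (\ref{induction}). The second follows by applying $\cL_\epsilon^{-1}$.

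Now fix $j>2+3/\beta$. We have $\int y^{(j)}=\int J_\epsilon\,\cL_\epsilon y^{(j)}$. So (\ref{Greenintegral}) and (\ref{induction}) give
$$G_{\Gamma_0}^{(j)}(\rho_\Lambda+6\eta+\epsilon)=\int J_\epsilon\,H^{(j)}(y_\epsilon)\,(y')^j+O\left(\int y_\epsilon^{2-j}\right).$$
As $(\epsilon,\theta)\to(0,0)$, the first integrand is equivalent to a non-zero constant times $y_\epsilon^{3/2-j}$. It is bounded when $\theta$ stays away from $0$. By (\ref{negativemoments}), the error term is smaller than the main term by a factor $\epsilon^{1/2}$, and
$$|G_{\Gamma_0}^{(j)}(\rho_\Lambda+6\eta+\epsilon)|\approx\epsilon^{3/\beta+3/2-j}=\epsilon^{\alpha-1-j}.$$
This tends to infinity, so $\rho_{\Gamma_0}=\rho_\Lambda+6\eta$. The theorem follows from (\ref{criterion}).
\end{proof}

\section{From the profiles to the main theorems}\label{Sectionproofs}

\subsection{The necessary condition}
The restriction $\alpha\geq3/2$ comes from a differential inequality. Its proof uses the familiar fact that the geometric mean of two positive supersolutions produces a Hardy weight, see for instance \cite{DFP}.

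\begin{proposition}\label{necessary}
Suppose that $f$ is regularly varying and realized. Then $f(n)\lesssim n^{-3/2}$.
\end{proposition}

\begin{proof}
Consider a standard walk that realizes $f$. The group is non-amenable, so $\rho<1$, and $G(\rho)<\infty$ by a theorem of Guivarc'h \cite[Theorem~7.8]{Woess}. Let $\rho<\lambda<1$ and write $G_x(w)=G(w,x)=(\lambda-P)^{-1}(w,x)$. For $s$ in the support of $\mu$, set
$$a_x(w,s)=\sqrt{\frac{G_x(ws)}{G_x(w)}},\qquad W_{x,y}(w)=\frac12\sum_s\mu(s)\big(a_x(w,s)-a_y(w,s)\big)^2.$$
Since $PG_x\leq\lambda G_x$, we have $\sum_s\mu(s)a_x(w,s)^2\leq\lambda$. Hence the function $h=\sqrt{G_xG_y}\in\ell^2(\Gamma)$ satisfies $(\lambda-P)h\geq W_{x,y}h$. Applying the resolvent gives
$$\sum_wG_e(w)h(w)W_{x,y}(w)\leq h(e).$$
Decomposing paths at their first visit to $w$ shows that $G_x(w)G_y(w)\leq G(\rho)G(x,y)$. We apply this to each parenthesis in the identity
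$$G_e^2G_x^2G_y^2=G_eh\cdot(G_xG_y)\,(G_eG_x)^{1/2}(G_eG_y)^{1/2}$$
and obtain
$$\sum_wG_e(w)^2G_x(w)^2G_y(w)^2W_{x,y}(w)\leq G(\rho)^2\,G(e,x)G(x,y)G(y,e).$$
Sum over $x$ and $y$, and translate by $w^{-1}$ on the left-hand side. Let $Z$ be a random element of $\Gamma$ with law $G(e,\cdot)^2/|G'(\lambda)|$. We get
$$|G'(\lambda)|^3\sum_s\mu(s)\operatorname{Var}\big(a_Z(e,s)\big)\leq\tfrac12G(\rho)^2G''(\lambda).$$
Each $a_Z(e,s)$ is bounded by $\mu(s)^{-1/2}$ and has fourth moment $1$. If all the variances tended to $0$ along a sequence $\lambda\to\rho$, then each $a_Z(e,s)$ would tend to $1$ in $L^2$. This contradicts $\sum_s\mu(s)a_Z(e,s)^2\leq\lambda\to\rho<1$. Therefore $|G'|^3\lesssim G''$ near $\rho$.

Let $-\alpha$ be the index of $f$. There is nothing to prove if $\alpha>3/2$. Otherwise, the Abelian theorem for power series gives (\ref{criterion}) for $j=1$ and $j=2$. The inequality becomes $\epsilon^{-6}f(1/\epsilon)^3\lesssim\epsilon^{-3}f(1/\epsilon)$, which is the claim.
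\end{proof}

\subsection{End of the proofs}
By Lemma~\ref{profiletoLLT}, it is enough to construct weights with the required profiles.

\begin{proof}[Proof of Theorem~\ref{thmprofiles}]
Proposition~\ref{necessary} gives the necessity in the second part. Theorem~\ref{thmcentral} covers all functions of index less than $-2$, as well as $n^{-2}(\log n)^\kappa$ for $\kappa<0$. Lazy simple random walk on $\F_2$ realizes $n^{-3/2}$.

In the remaining cases, we take a group $A$ with a suitable profile $f_0$ from Theorem~\ref{thmcentral}. We then apply the second part of Proposition~\ref{freeproduct} to $\Lambda=A*\Z$, and we conclude with (\ref{criterion}) for $j=2$.

\textit{Case 1: $f$ has index $-\alpha$, with $3/2<\alpha<2$.}
The function $E(\epsilon)=\epsilon^{-1}f(1/\epsilon)$ has index $\alpha-1\in(1/2,1)$ at $0$. Let $E_0$ be an asymptotic inverse of $E$ and put $f_0(n)=E_0(1/n)/n$. The index of $f_0$ is $-\alpha/(\alpha-1)\in(-3,-2)$. We have $S(h)\approx h^{-2}E_0(h)$, hence $S_1(h)\approx h^{-1}E_0(h)$ and $\epsilon\approx E_0(h)$. So $h\approx E(\epsilon)$ and
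$$G_\Lambda''(\rho_\Lambda+\epsilon)\approx h\,\epsilon^{-2}\approx\epsilon^{-3}f(1/\epsilon).$$

\textit{Case 2: $f(n)=n^{-2}(\log n)^\kappa$, with $\kappa\geq0$.}
Take $f_0(n)=n^{-2}(\log n)^{-\kappa-2}$. Then $S(h)\approx h^{-1}|\log h|^{-\kappa-2}$, $S_1(h)\approx|\log h|^{-\kappa-1}$ and $\epsilon\approx h|\log h|^{-\kappa-1}$. Therefore
$$G_\Lambda''(\rho_\Lambda+\epsilon)\approx h^{-1}|\log h|^{2\kappa+1}\approx\epsilon^{-1}|\log\epsilon|^\kappa.$$

\textit{Case 3: $f(n)=n^{-3/2}(\log n)^\kappa$, with $\kappa<0$.}
Take $f_0(n)=n^{-3}(\log n)^{-2\kappa-1}$. Integrating (\ref{criterion}) for $j=3$ gives $S(h)\approx|\log h|^{-2\kappa}$. Then $S_1(h)\approx h|\log h|^{-2\kappa}$ and $\epsilon\approx h^2|\log h|^{-2\kappa}$, so
\[
G_\Lambda''(\rho_\Lambda+\epsilon)\approx h^{-3}|\log h|^{4\kappa}\approx\epsilon^{-3/2}|\log\epsilon|^\kappa.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmexponents}]
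Non-elementary relatively hyperbolic groups are non-amenable, so the second statement implies the first. The first implies the third by Proposition~\ref{necessary}.

Let $\alpha\geq3/2$. If $\alpha=3/2$, take a free group. If $3/2<\alpha\leq2$, Cases 1 and 2 above realize $n^{-\alpha}$ on a group $A*\Z$. If $\alpha>2$, take $A$ with profile $n^{-\alpha}$ from Theorem~\ref{thmcentral}, and apply the first part of Proposition~\ref{freeproduct} to $A*\Z$. In both situations, $A*\Z$ is non-elementary and hyperbolic relative to $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcontinuum}]
Given $\alpha>4$, choose $b<b_c$ so that (\ref{beta}) holds with $\beta=3/(\alpha-5/2)<2$. Theorem~\ref{thmfp} and Lemma~\ref{profiletoLLT} give the local limit theorem for $\mu_{b,\eta}$. The first part of Proposition~\ref{freeproduct} transfers the profile $n^{-\alpha}$ to $\Gamma_0*\Z$.
\end{proof}

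\end{document}
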